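# Linear potentials on Lorentzian graphs and the Born–Infeld model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pointwise gradient estimate, in terms of a linear Riesz potential, for variational solutions of the prescribed Lorentzian mean curvature equation whose datum is an arbitrary signed measure. In the whole space, it says that the Born–Infeld displacement field is bounded by the Coulomb integral of the total variation of the charge, provided distances are measured by the Lorentzian separation on the graph. With Euclidean distances the estimate is false. No smallness, integrability or a priori spacelikeness is required. As a consequence we obtain a partial regularity theorem for all measures: apart from light rays that leave the domain, the graph has a spacelike tangent plane outside a set of Hausdorff dimension at most $n-1$. This bound is optimal, and addresses Bartnik's question on non-isolated singularities. We also obtain regularity criteria involving potentials independent of the solution, and an extension of the Calabi–Bernstein and Cheng–Yau theorems to charged entire graphs with no prescribed behaviour at infinity.

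## 1. Coulomb's bound, non-isolated singularities, and Bernstein's problem

This paper concerns spacelike hypersurfaces whose Lorentzian mean curvature is a measure. The equation is
$$
-\mathcal Mu:=-\operatorname{div}\left(\frac{Du}{\sqrt{1-|Du|^2}}\right)=\mu\qquad\text{in }\Omega. \tag{1.1}
$$
In Born–Infeld electrostatics $\mu$ is the charge, $u$ is the potential and $h_uDu$ is the displacement field, where
$$
h_u:=\frac1{\sqrt{1-|Du|^2}}
$$
is the boost function. The ellipticity ratio of (1.1) is $h_u^2$, so the regularity theory rests on upper bounds for $h_u$.

Throughout, $n\ge2$, the set $\Omega\subset\mathbb R^n$ is open and convex, and $\mu$ is a signed Radon measure on $\Omega$. Local statements apply in any open set by restriction to a ball. A function is *weakly spacelike* if it is $1$-Lipschitz. A *light segment* is a nondegenerate segment whose endpoints satisfy $|u(x)-u(y)|=|x-y|$. We set
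$$
H(z):=1-\sqrt{1-|z|^2},\qquad \mathcal E_\mu(v;U):=\int_UH(Dv)\,dx-\int_Uv\,d\mu .
$$

**Definition 1.1.** A weakly spacelike $u$ is a *local minimizer* in $\Omega$ if $\mathcal E_\mu(u;U)\le\mathcal E_\mu(v;U)$ whenever $U\Subset\Omega$ is open and $v$ is weakly spacelike with $\operatorname{supp}(v-u)\Subset U$. A point $x_0$ is *regular* if $u$ is differentiable at $x_0$, $x_0$ is a Lebesgue point of $Du$, and $|Du(x_0)|<1$.

Weak solutions of (1.1) are local minimizers, by convexity. The converse can fail [5], and we never assume that the equation holds.

Bounded charges were treated by Bartnik and Simon [2], and the problem in $\mathbb R^n$ was set up in [3]. Gradient bounds for $\mu\in L^q$, $q>n$, are in [4, 12], while [5] studies $L^2$ charges plus certain singular parts. De Filippis and Mingione [9] recently found the sharp Lorentz-space threshold for the propagation of light segments. They also bounded $h_u$ for $\mu\in L(n,1)$ when $n\ge3$.

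### 1.1. The linear potential estimate

For uniformly elliptic equations $-\operatorname{div}a(Du)=\mu$, and for the $p$-Laplacian, gradient bounds in function spaces follow from a single pointwise inequality, due to Mingione [17] and Kuusi and Mingione [14]:
$$
|a(Du(x_0))|\le \frac{c}{R^n}\int_{B_R(x_0)}|a(Du)|\,dx+c\,\mathbf I^\mu_1(x_0,R),\qquad \mathbf I_1^\mu(x_0,R):=\int_0^R\frac{|\mu|(B_s(x_0))}{s^{n-1}}\frac{ds}s . \tag{1.2}
$$

This inequality is false for (1.1). The solution built in [9, Theorem 1.4], for $n\ge3$, has a light segment, an integrable flux, and a charge bounded by a multiple of the inverse distance to the segment. At distance $d$ from the midpoint, in a normal direction, $h_u$ is of order $1/d$, whereas $\mathbf I_1^\mu\lesssim\log(1/d)$.

The natural replacement uses the Lorentzian separation and its balls:
$$
\ell_u(x,y):=\sqrt{|x-y|^2-|u(x)-u(y)|^2},\qquad K_s(x_0):=\{x\in\Omega:\ \ell_u(x,x_0)<s\},
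$$
$$
\mathbf I^\mu_u(x_0,\rho):=\int_0^\rho\frac{|\mu|(K_s(x_0))}{s^{n-1}}\frac{ds}s .
$$
Up to a constant, this potential was introduced in [9]. Building on [2, 4], it is shown in [9, Theorem 1.18] that, for some $\gamma>0$,
$$
h_u(x_0)^{-\gamma}\ge\frac1{|K_\rho(x_0)|}\int_{K_\rho(x_0)}h_u^{-\gamma-1}dx-c\int_0^\rho\frac{\int_{K_s(x_0)}\mu^2\,dx}{s^{n-2}}\frac{ds}s-c\,\mathbf I_u^\mu(x_0,\rho).
$$
That result is proved for charges already known to produce $C^1$ solutions. It contains $\mu^2$, which has no meaning for measures, and it is informative only when both potentials are small. Our main result removes these three restrictions.

**Theorem 1.2 (Linear potential estimate).** *Let $u$ be a local minimizer in $\Omega$, and let $K_\rho(x_0)\Subset\Omega$. If $\mathbf I_u^\mu(x_0,\rho)<\infty$, then $x_0$ is regular and*
$$
h_u(x_0)\le c\,\frac{|K_\rho(x_0)|}{\rho^n}+c\,\mathbf I_u^\mu(x_0,\rho). \tag{1.3}
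$$
*In the opposite direction,*
$$
\frac{\operatorname{diam}K_{\rho/20}(x_0)}{\rho}\le c\,h_u(x_0)+c\,\mathbf I_u^\mu(x_0,\rho). \tag{1.4}
$$
*The constant $c$ depends only on $n$.*

The area element of the graph is $dA=dx/h_u$. The first term on the right of (1.3) is therefore an intrinsic average of $h_u$, and (1.3) is the exact counterpart of (1.2).

We denote by $\Omega_u$ the set of points $x_0$ such that $K_\rho(x_0)\Subset\Omega$ for some $\rho>0$. Equivalently, no light ray issuing from $x_0$ reaches $\partial\Omega$ or infinity. A restriction of this kind is necessary, since a null hyperplane is a local minimizer for every $\mu$.

In the whole space the estimate takes the form of Coulomb's law.

**Theorem 1.3 (Coulomb's bound).** *Let $u$ be a local minimizer in $\mathbb R^n$ with $u(x)=\langle p,x\rangle+o(|x|)$ at infinity, where $|p|<1$. Every point $x$ at which the right-hand side below is finite is regular, and*
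$$
\left|\frac{Du(x)}{\sqrt{1-|Du(x)|^2}}-\frac p{\sqrt{1-|p|^2}}\right|\le c(n)\int_{\mathbb R^n}\frac{d|\mu|(y)}{\big(|x-y|^2-|u(x)-u(y)|^2\big)^{(n-1)/2}} . \tag{1.5}
$$

The constant does not depend on the background field $p$. Finite energy minimizers have $p=0$ by [9, Section 3]. For $p=0$ and weak fields, (1.5) reduces to the classical bound for Poisson's equation.

### 1.2. Non-isolated singularities

Ecker [10] described isolated singularities of area maximizers, and Bartnik [1] asked about non-isolated ones. For $\mu\in L^2$, the light segments and the set $\{|Du|=1\}$ have dimension at most $n-2$ [9]. For general measures we prove that the singular set obeys the same dimension bound as for the Laplacian.

**Theorem 1.4 (Partial regularity).** *Let $u$ be a local minimizer in $\Omega$. There is a set $S$ with $\dim_{\mathcal H}S\le n-1$ such that every $x_0\in\Omega_u\setminus S$ is regular and satisfies $\mathbf I_u^\mu(x_0,\rho)<\infty$ for small $\rho$.*

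The function $u=-|x_n|/2$, generated by a surface charge, shows that the bound $n-1$ is optimal.

### 1.3. Riesz potentials in moving frames

The potential $\mathbf I_u^\mu$ depends on $u$. There is also an estimate whose potentials depend only on $\mu$. For $|p|<1$ put
$$
\lambda_p:=\frac1{\sqrt{1-|p|^2}},\qquad E_p(x_0,s):=\{x:\ |x-x_0|^2-\langle p,x-x_0\rangle^2<s^2\}.
$$
This ellipsoid has one semiaxis of length $\lambda_ps$ and $n-1$ semiaxes of length $s$. The Riesz potential in the rest frame of the hyperplane of slope $p$ is
$$
\mathbf R^\mu_p(x_0,\rho):=\frac1{\lambda_p}\int_0^\rho\frac{|\mu|(E_p(x_0,s))}{s^{n-1}}\frac{ds}s .
$$
The *chord boost*
$$
\Lambda_u(x_0,r):=\max_{|x-x_0|=r}\frac r{\ell_u(x,x_0)}\in[1,\infty]
$$
involves no derivatives of $u$.

**Theorem 1.5 (Potential estimate in moving frames).** *There is $c=c(n)$ with the following property. Let $u$ be a local minimizer in $\Omega$, let $B_{10R}(x_0)\Subset\Omega$, and let $\Lambda_u(x_0,R)\le\lambda<\infty$. Assume that*
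$$
\mathbf R_p^\mu(x_0,10R/\lambda)\le1/c\qquad\text{for every $p$ with }\lambda_p=\lambda .
$$
*Then $x_0$ is regular and $h_u(x_0)\le c\lambda$. If $\lambda=\Lambda_u(x_0,R)$, then also $h_u(x_0)\ge\lambda/c$.*

The form of this statement parallels the intrinsic parabolic estimates of [15]. Since $E_p(x_0,s)\subset B_{\lambda_ps}(x_0)$, we have
$$
\mathbf R_p^\mu(x_0,\rho)\le\lambda_p^{n-2}\,\mathbf I_1^\mu(x_0,\lambda_p\rho). \tag{1.6}
$$
In the plane the boost drops out of (1.6), and Theorem 1.5 immediately gives the classical criterion.

**Corollary 1.6.** *Let $n=2$. If $x_0$ lies on no light segment and $\mathbf I_1^\mu(x_0,R)<\infty$ for some $R>0$, then $x_0$ is regular.*

In every dimension, set $\omega_\mu(s):=s^{1-n}\sup_x|\mu|(B_s(x)\cap\Omega)$.

**Corollary 1.7 (Gradient continuity).** *If $\int_0^1\omega_\mu(s)\,ds/s<\infty$, then $\Omega_u$ is open. In $\Omega_u$ the function $u$ is $C^1$, satisfies $|Du|<1$, and solves (1.1) weakly.*

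This covers $L(n,1)$ for every $n\ge2$. It also covers singular measures with $|\mu|(B_s)\le Cs^{n-1+\alpha}$, $\alpha>0$.

### 1.4. Calabi–Bernstein and Cheng–Yau with charges

Entire maximal graphs are hyperplanes [6, 7]; for exterior domains see [13]. The stability result of [9, Theorem 1.12] applies to graphs of finite energy, which are horizontal at infinity by assumption. Here nothing is assumed about the asymptotic behaviour of $u$.

**Theorem 1.8 (Bernstein theorem with charges).** *Let $u$ be a local minimizer in $\mathbb R^n$. Suppose that there is a point $x_0$, from which no light half-line issues, such that $\mathbf I_u^\mu(x_0,\infty)<\infty$. Then $u(x)=\langle p,x\rangle+o(|x|)$ for some $|p|<1$, and hence (1.5) holds.*

**Corollary 1.9.** *Let $u$ be a local minimizer in $\mathbb R^n$ with $\mu\in L(n,1)(\mathbb R^n)$. Either its graph is a null hyperplane, or $u\in C^1(\mathbb R^n)$, $Du(x)\to p$ as $|x|\to\infty$ for some $|p|<1$, and*
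$$
\sup_{\mathbb R^n}\big|h_u^{1/n}-\lambda_p^{1/n}\big|\le c(n)\|\mu\|_{L(n,1)} .
$$

### 1.5. Plan of the paper

Earlier estimates differentiate the equation, which is the source of the term $\mu^2$. We follow the graph through a sequence of Lorentz frames instead.

- Section 2 recalls the results of [2] and sets up rest frames.
- Section 3 proves an excess decay estimate in the style of De Giorgi. It is linear in the mass of the charge and uniform in the boost.
- Section 4 is the non-perturbative step. In the rest frame of its steepest chord, a minimizer with small charge is close to a maximal graph that cannot be null at the base point.
- Section 5 combines the two through an exit time argument, a device taken from [14, 15], and proves the potential estimates.
- Section 6 proves Theorem 1.4 by comparing $u$ with minimizers whose charge is dominated by a mollified Frostman measure.
- Section 7 deals with entire graphs.

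## 2. Preliminaries, rest frames

### 2.1. Notation

The letter $c$ denotes positive constants depending only on $n$. We extend $u$ to a $1$-Lipschitz function on $\mathbb R^n$, and $\mu$ by zero. From now on the sets $K_s$ are taken in $\mathbb R^n$.

When working at one point we assume $x_0=0$ and $u(0)=0$. We then write $\ell(x)$, $K_s$, $E_p(s)$, $\Lambda(r)$, $\mathbf I_u^\mu(\rho)$, and so on.

The functions $|x|\pm u(x)$ are nonnegative and nondecreasing along half-lines from the origin, and so is $\ell$. Thus $K_s$ is star-shaped and contains $B_s$. It is unaffected by the extension whenever it was compactly contained in $\Omega$.

Local minimality is preserved by the scaling $u\mapsto u(s\,\cdot)/s$, $\mu\mapsto s^{1-n}\mu(s\,\cdot)$.

### 2.2. The Dirichlet problem

Let $D$ be a bounded convex open set and let $g$ be weakly spacelike on $\overline D$. For every finite measure $\mu$, the functional $\mathcal E_\mu(\cdot\,;D)$ has a unique weakly spacelike minimizer with boundary values $g$, by Ascoli's theorem and strict convexity. A local minimizer in $\Omega$ is such a minimizer in every convex $D\Subset\Omega$.

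**Theorem 2.1** (Bartnik and Simon [2, Theorem 4.1 and Corollary 4.2]).

*(a) Let $0<\theta<1$ and let $f$ be smooth and bounded. The minimizer $v$ of $\mathcal E_f(\cdot\,;D)$ with boundary values $\theta g$ is smooth in $D$, with $|Dv|<1$ and $-\mathcal Mv=f$.*

*(b) The minimizer $v$ of $\mathcal E_0(\cdot\,;D)$ with boundary values $g$ is smooth, with $|Dv|<1$, near every point of $D$ that does not lie on a light segment with both endpoints on $\partial D$.*

**Theorem 2.2** (Calabi [6], Cheng and Yau [7], Ecker [10]). *Local minimizers in $\mathbb R^n$ with $\mu=0$ are affine.*

Indeed, by (b) such a minimizer is either a smooth entire maximal graph or contains a whole light line. A $1$-Lipschitz function with a light line is affine.

**Lemma 2.3.** *Let $\theta_j\uparrow1$. Let $f_j$ be smooth bounded functions, bounded in $L^1(D)$ and converging weakly$^*$ to a measure $\mu$ on $D$. Then the solutions $u_j$ given by Theorem 2.1(a) converge uniformly to the minimizer of $\mathcal E_\mu(\cdot\,;D)$ with boundary values $g$.*

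*Proof.* Let $\tilde u$ be the uniform limit of a subsequence, and let $v$ be a competitor with boundary values $g$. Comparison with $\theta_jv$ gives
$$
\int_DH(Du_j)\,dx\le\int_DH(Dv)\,dx+\int_Df_j\,(u_j-\theta_jv)\,dx .
$$
Here $u_j-\theta_jv\to\tilde u-v$ uniformly, and the limit vanishes on $\partial D$. Lower semicontinuity yields $\mathcal E_\mu(\tilde u;D)\le\mathcal E_\mu(v;D)$. ∎

The next lemma is a truncated version of the comparison in [9, Section 6].

**Lemma 2.4.** *Let $u$ be a local minimizer in $\Omega$. Let $\phi$ be smooth on an open set $U$, with $|D\phi|<1$ and $\mathcal M\phi\ge\kappa>0$. If $G:=\{x\in U:\phi(x)>u(x)\}\Subset U\cap\Omega$, then $\kappa|G|\le|\mu|(G)$.*

*Proof.* Let $z_t:=\min\{(\phi-u)_+,t\}$, extended by zero. The gradient of $u+z_t$ equals $Du$ or $D\phi$ almost everywhere, so $u+z_t$ is a competitor. By convexity of $H$,
$$
0\le\int\langle\partial H(D\phi),Dz_t\rangle\,dx-\int z_t\,d\mu\le-\kappa\int z_t\,dx+t\,|\mu|(G).
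$$
Divide by $t$ and let $t\downarrow0$. ∎

### 2.3. Rest frames

Let $|p|<1$. Let $A_p$ be the linear map that multiplies by $\lambda_p$ along $p$ and is the identity on $p^\perp$, so that $E_p(s)=A_pB_s$. For a spacetime point $(x,t)$, put
$$
y:=A_p^{-1}x,\qquad t':=\lambda_p(t-\langle p,x\rangle),\qquad x':=y-t'p .
$$
The map $(x,t)\mapsto(x',t')$ is a Lorentz boost.

The graph of $u$ meets each timelike line exactly once. It is therefore the graph $t'=v_p(x')$ of a weakly spacelike function on $\mathbb R^n$. We shall also regard $t'$ as a function of $y$, namely
$$
w_p(y):=\lambda_p\big(u(A_py)-\langle p,A_py\rangle\big).
$$
Then $w_p(y)$ is the unique solution $\tau$ of $\tau=v_p(y-\tau p)$, and
$$
\ell(A_py)^2=|y-w_p(y)p|^2-w_p(y)^2,\qquad\text{so that}\qquad\ell(A_py)\le|y|+|w_p(y)| . \tag{2.1}
$$

Set $Q_p(\xi):=(1-\langle p,\xi\rangle)^2-|\xi|^2$ and $F_p:=-\sqrt{Q_p}$. A direct computation gives
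$$
Du=p+\lambda_p^{-1}A_p^{-1}Dw_p,\qquad1-|Du|^2=\lambda_p^{-2}Q_p(Dw_p),\qquad A_p^{-1}\partial H(Du)=\partial F_p(Dw_p). \tag{2.2}
$$
The function $F_p$ is convex on the ellipsoid $\mathcal O_p:=\{\xi:|\xi|+\langle p,\xi\rangle<1\}$, which contains $B_{1/2}$ and corresponds to $\{|Du|<1\}$. For smooth solutions, (1.1) becomes
$$
-\operatorname{div}\partial F_p(Dw_p)=\nu,\qquad\text{where }\ \nu(B):=\lambda_p^{-1}\mu(A_pB). \tag{2.3}
$$

The hyperbolic distance between two slopes is defined by $\cosh\mathsf d(p,q):=\lambda_p\lambda_q(1-\langle p,q\rangle)$. With $N:=\exp\mathsf d(p,q)$ we have
$$
\lambda_q\le N\lambda_p,\qquad E_q(s)\subset E_p(Ns). \tag{2.4}
$$
The first relation follows from $\lambda_p=\cosh\mathsf d(0,p)$. For the second, let $x\in E_q(s)$. In the rest frame of $p$, the vector $(x,\langle q,x\rangle)$ satisfies $|x'|<s\cosh\mathsf d$ and $|t'|\le s\sinh\mathsf d$. Hence $|y|<Ns$.

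### 2.4. Steepest chords

Let $s(r):=\min_{|x|=r}\ell(x)$. This function is continuous and nondecreasing, and
$$
\Lambda(r)=r/s(r),\qquad K_{s(r)}\subset B_r .
$$
If $K_\sigma$ is bounded and $r=\sup_{K_\sigma}|x|$, then $s(r)=\sigma$.

Suppose that $s=s(r)>0$ and that the minimum is attained at $x_1=r\mathbf e$, $|\mathbf e|=1$. We call $p:=(u(x_1)/r)\,\mathbf e$ a *steepest slope at radius $r$*. It satisfies
$$
\lambda_p=\Lambda(r),\qquad v_p(0)=v_p(s\mathbf e)=0,\qquad K_s\subset B_{\lambda_ps}. \tag{2.5}
$$
Moreover,
$$
\Lambda(r)\le c\,|K_{2s}|/s^n . \tag{2.6}
$$
To see this, take $\zeta\perp\mathbf e$ with $|\zeta|<s/4$. On the segment $x'=\zeta+t\mathbf e$, $0\le t\le s$, the graph has $\ell<2s$, and $|v_p|<s/4$ at both endpoints. The point $y=x'+v_p(x')p$ therefore covers an interval of length at least $s/2$ on the line $\zeta+\mathbb R\mathbf e$. So $s^n\le c|A_p^{-1}K_{2s}|$, which is (2.6).

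## 3. Excess decay, uniformly in the boost

As $|p|\to1$ the ellipsoid $\mathcal O_p$ becomes unbounded, and $w_p$ is no longer uniformly Lipschitz. The following bounds nevertheless hold uniformly in $p$.

**Lemma 3.1.** *Let $|p|<1$, $|\xi|\le1/8$ and $\xi+\zeta\in\mathcal O_p$. Put*
$$
a(\zeta):=\partial F_p(\xi+\zeta)-\partial F_p(\xi),\qquad\Phi(\zeta):=\langle a(\zeta),\zeta\rangle,\qquad\mathbb A:=\partial^2F_p(\xi).
$$
*Then $c^{-1}\mathbb I\le\mathbb A\le c\,\mathbb I$, and*
$$
|\zeta|+|a(\zeta)|\le c\big(\sqrt{\Phi(\zeta)}+\Phi(\zeta)\big),\qquad|a(\zeta)-\mathbb A\zeta|\le c\,\Phi(\zeta). \tag{3.1}
$$

*Proof.* For $|p|\le1$ and $|\xi|\le1/4$ we have $Q_p(\xi)\ge1/2$ and
$$
\partial^2F_p(\xi)=\frac{\mathbb I-p\otimes p}{Q_p^{1/2}}+\frac{g\otimes g}{Q_p^{3/2}},\qquad g:=\xi+(1-\langle p,\xi\rangle)p .
$$
This matrix is positive definite even when $|p|=1$, because then $\langle g,p\rangle=1$. By compactness, $F_p$ is smooth and uniformly convex on $\overline B_{1/4}$, uniformly in $p$. This proves the bound on $\mathbb A$, and (3.1) for $|\zeta|\le1/8$.

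Let $|\zeta|>1/8$. Monotonicity of $a$ along the segment from $0$ to $\zeta$ gives $|\zeta|\le c\,\Phi(\zeta)$. For $|\eta|=1/8$, the inequality $\langle a(\zeta)-a(\eta),\zeta-\eta\rangle\ge0$ gives
$$
\langle a(\zeta),\eta\rangle\le\Phi(\zeta)+c(1+|\zeta|)\le c\,\Phi(\zeta).
$$
So $|\zeta|+|a(\zeta)|\le c\,\Phi(\zeta)$, and (3.1) follows. ∎

Fix $p$ and write $w=w_p$. For an affine function $L$ define
$$
X(L,r):=\frac1{r^{n+1}}\int_{B_r}|w-L|\,dy,\qquad m(r):=\frac{|\mu|(E_p(r))}{\lambda_pr^{n-1}} .
$$

**Lemma 3.2 (Excess decay).** *There are $\sigma,\varepsilon_1\in(0,1/4)$, depending only on $n$, with the following property. Let $u$ be a local minimizer in $\Omega$, let $E_p(r)\Subset\Omega$, and let $|DL|\le1/8$. Assume that $X:=X(L,r)$ and $m:=m(r)$ satisfy $X+m\le\varepsilon_1$. Then*
$$
\sup_{B_{3r/4}}|w-L|\le c\,rX^{1/(n+1)},\qquad\frac1{r^n}\int_{B_{r/2}}|Dw-DL|\,dy\le c\sqrt{X+m}, \tag{3.2}
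$$
*and there is an affine function $L'$ such that*
$$
X(L',\sigma r)\le\tfrac12X+c\,m,\qquad|DL'-DL|\le c\,(X+m). \tag{3.3}
$$

*Proof.* We may take $r=1$. Apply Lemma 2.3 in $D=E_p(1)$, with $g=u$ and with mollifications of $\mu$. The conclusions pass to uniform limits. It therefore suffices to treat smooth solutions of (2.3) in $B_1$, with $m$ replaced by $\int_{B_{3/4}}|\nu|$ and with $X+m\le2\varepsilon_1$.

Put $z:=w-L$, and use the notation of Lemma 3.1 with $\xi=DL$. Thus $-\operatorname{div}a(Dz)=\nu$. We abbreviate $a=a(Dz)$, $\Phi=\Phi(Dz)$ and $\delta:=\sup_{B_{3/4}}|z|$. We may assume $\delta>0$.

*Step 1: The uniform bound.* Since $Dw\in\mathcal O_p$, we have $\langle Dw,p+\theta\rangle\le1$ whenever $|\theta|\le1$. For $y\in B_{3/4}$ and $0<t\le1/8$ it follows that
$$
z\le z(y)+2t\ \text{ in }B_t(y+tp),\qquad z\ge z(y)-2t\ \text{ in }B_t(y-tp).
$$
Take $t=\min\{|z(y)|/4,1/8\}$. On one of these two balls $|z|\ge|z(y)|/2$, so $|z(y)|\,t^n\le cX$. For small $\varepsilon_1$ this gives
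$$
\delta^{n+1}\le cX, \tag{3.4}
$$
which is the first part of (3.2).

*Step 2: A rough energy bound.* Fix a smooth $\psi$ with $|\psi|\le2$, with $\psi=-2$ on $B_{5/8}$, and with $\psi=2$ near $\partial B_{3/4}$. Test the equation with $(z-\delta\psi)_+$, which has compact support in $B_{3/4}$:
$$
\int_{B_{3/4}\cap\{z>\delta\psi\}}\big(\Phi-\delta\langle a,D\psi\rangle\big)\,dy\le3\delta m .
$$
By (3.1), $\delta|a||D\psi|\le\Phi/2+c\delta^2$ when $\delta$ is small. The domain of integration contains $B_{5/8}$. Hence
$$
\int_{B_{5/8}}\Phi\,dy\le c . \tag{3.5}
$$

*Step 3: A superlinear energy bound.* Let $\eta\in C_c^\infty(B_{5/8})$ be a cut-off function equal to $1$ on $B_{1/2}$, and let $k=n+2$. Testing with $\eta^kz$ and using (3.1), we get
$$
\int\eta^k\Phi\,dy\le c\int\eta^{k-1}|z|\big(\sqrt\Phi+\Phi\big)\,dy+\delta m .
$$
Young's inequality gives
$$
c\,\eta^{k-1}|z|\sqrt\Phi\le\tfrac14\eta^k\Phi+c\,z^2,\qquad c\,\eta^{k-1}|z|\,\Phi\le\tfrac14\eta^k\Phi+c\,\delta^k\Phi .
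$$
Using (3.5) and then (3.4), we obtain
$$
\int_{B_{1/2}}\Phi\,dy\le c\,(\delta X+\delta^{n+2}+\delta m)\le c\,\delta\,(X+m). \tag{3.6}
$$
Together with (3.1), this yields the second part of (3.2).

*Step 4: Linearization.* Put $Y:=a-\mathbb ADz$, so that $-\operatorname{div}(\mathbb ADz)=\nu+\operatorname{div}Y$. By (3.1) and (3.6),
$$
\|Y\|_{L^1(B_{1/2})}\le c\,\delta\,(X+m).
$$
Let $\Gamma$ be the fundamental solution of $-\operatorname{div}(\mathbb AD\,\cdot)$, and set
$$
z_1:=\Gamma*(\nu\mathbf 1_{B_{1/2}})+\sum_iD_i\Gamma*(Y_i\mathbf 1_{B_{1/2}}).
$$
Both $\Gamma$ and $D\Gamma$ are locally integrable, so $\|z_1\|_{L^1(B_1)}\le c\,(m+\delta X)$.

The difference $z-z_1$ is $\mathbb A$-harmonic in $B_{1/2}$. Its $C^2$ norm on $B_{1/4}$ is therefore at most $c\,(X+m)$. Let $L'-L$ be its first order Taylor polynomial at the origin. Then $|DL'-DL|\le c\,(X+m)$ and
$$
X(L',\sigma)\le c\,\sigma\,(X+m)+c\,\sigma^{-n-1}(m+\delta X).
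$$
Choose first $\sigma$ small and then, using (3.4), $\varepsilon_1$ small. This proves (3.3). ∎

To treat both kinds of potentials at once, we define
$$
\mathbf J_p(s_0,\rho):=\frac1{\lambda_p}\int_{s_0}^\rho\frac{|\mu|(E_p(s)\cap K_{2s})}{s^{n-1}}\frac{ds}s .
$$
Clearly
$$
\mathbf J_p(0,\rho)\le\mathbf R_p^\mu(\rho),\qquad\mathbf J_p(0,\rho)\le2^{n-1}\lambda_p^{-1}\,\mathbf I_u^\mu(2\rho). \tag{3.7}
$$

**Proposition 3.3.** *There is $\varepsilon_0=\varepsilon_0(n)\in(0,1)$ with the following property. Let $u$ be a local minimizer in $\Omega$, let $E_p(\rho)\Subset\Omega$, and let $0\le s_0<\rho$. Assume that*
$$
\varepsilon:=\rho^{-1}\sup_{B_\rho}|w_p|+\mathbf J_p(s_0,\rho)\le\varepsilon_0 .
$$

*(i) For $s_0\le|y|\le\rho$ we have $|w_p(y)|\le c\,\varepsilon^{1/(n+1)}|y|$.*

*(ii) If $s_0=0$, then the origin is regular, $\mathsf d(Du(0),p)\le c\varepsilon$, and*
$$
|h_u(0)-\lambda_p|+|\partial H(Du(0))-\partial H(p)|\le c\,\lambda_p\,\varepsilon .
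$$

*Proof.* Let $r_k:=\sigma^k\rho/2$, $m_k:=m(r_k)$ and $L_0:=0$. As long as $r_k\ge s_0$, we apply Lemma 3.2 at the radius $r_k$ to produce $L_{k+1}$, and we write $X_k:=X(L_k,r_k)$. We check by induction that this is possible and that
$$
\sup_{B_{r_k}}|w|\le r_k/4 . \tag{3.8}
$$
For $k=0$, (3.8) holds and $X_0\le c\varepsilon$.

Suppose that $L_0,\dots,L_k$ have been constructed, that (3.8) holds up to the index $k$, and that $r_k\ge s_0$. By (2.1), $E_p(r_i)\subset K_{2r_i}$ for $i\le k$. Hence $m_i\le c\,\mathbf J_p(r_i,2r_i)$, and these intervals are disjoint. Summing (3.3) gives
$$
\sum_{i\le k}(m_i+X_i)+|DL_k|\le c\,\varepsilon,
$$
with $c$ independent of $k$. For small $\varepsilon_0$, Lemma 3.2 therefore applies at $r_k$. Since $w(0)=0$, (3.2) gives
$$
|w(y)-\langle DL_k,y\rangle|\le c\,r_kX_k^{1/(n+1)}\qquad\text{in }B_{3r_k/4}. \tag{3.9}
$$
In particular $|w|\le c\,\varepsilon^{1/(n+1)}r_k$ in this ball. For small $\varepsilon_0$ this implies (3.8) with the index $k+1$, and the induction is complete.

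The last bound proves (i) for $|y|\le3r_0/4$, on choosing $k$ with $3r_{k+1}/4<|y|\le3r_k/4$. For larger $|y|$, (i) follows from the hypothesis.

If $s_0=0$, then $X_k+m_k\to0$, and $DL_k$ converges to some $\xi$ with $|\xi|\le c\varepsilon$. By (3.9) and (3.2), $w$ is differentiable at the origin with gradient $\xi$, and the origin is a Lebesgue point of $Dw$. In the rest frame of $p$, the tangent plane has slope $\xi/(1-\langle p,\xi\rangle)$. This bounds $\mathsf d(Du(0),p)$. The remaining inequality follows from (2.2), because $|Q_p(\xi)-1|\le c|\xi|$. ∎

## 4. Flatness in the frame of the steepest chord

Proposition 3.3 requires a frame in which the graph is flat. We now find such a frame.

There is one difficulty. When $\lambda_p$ is large, the hypothesis allows charges of mass up to a small multiple of $\lambda_p$, and the graph might be nearly horizontal where they sit. We avoid it by testing only with barriers that have bounded slope in the moving frame.

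**Lemma 4.1 (Compactness).** *Let $u_j$ be local minimizers in $\Omega_j$, with charges $\mu_j$ and $u_j(0)=0$. Let $|p_j|<1$ and $\lambda_j:=\lambda_{p_j}$. Let $D_j:=E_{p_j}(9)\cap K_9$, where $K_9$ is the ball associated with $u_j$. Assume that*
$$
D_j\Subset\Omega_j,\qquad|\mu_j|(D_j)/\lambda_j\to0 .
$$
*If the functions $v_j$ representing the graphs in the rest frames of $p_j$ converge locally uniformly to $v$, then $v$ minimizes $\mathcal E_0(\cdot\,;B_4)$ for its boundary values.*

*Proof.* The part of the graph of $v_j$ over $\overline B_4$ has $|y|\le8$ and $\ell\le4$. In the original coordinates it therefore lies over $D_j$.

Let $\bar v$ be the minimizer of $\mathcal E_0(\cdot\,;B_4)$ with boundary values $v$. For $0<\kappa<1$, let $\phi_\kappa$ be the solution, given by Theorem 2.1(a), of $\mathcal M\phi_\kappa=\kappa$ in $B_4$ with boundary values $(1-\kappa)v$. Put $\phi:=\phi_\kappa-5\kappa$. Then $\phi<v_j$ on $\partial B_4$ for large $j$.

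We claim that $\phi\le v$ in $B_4$. If not, there is a ball $B'\Subset B_4$ contained in $G_j':=\{\phi>v_j\}\Subset B_4$ for all large $j$.

Regard the graph of $\phi$ as a hypersurface in the rest frame of $p_j$. In the original coordinates it is the graph of a smooth function $\tilde\phi_j$ over $\Psi_j(B_4)$, where
$$
\Psi_j(x'):=A_{p_j}\big(x'+\phi(x')p_j\big).
$$
The map $\Psi_j$ is injective, with Jacobian $\lambda_j(1+\langle p_j,D\phi\rangle)>0$. Mean curvature is Lorentz invariant, and so is the property of lying to the future of a graph. Hence
$$
\mathcal M\tilde\phi_j=\kappa,\qquad G_j:=\{\tilde\phi_j>u_j\}=\Psi_j(G_j').
$$

Next we show that $G_j\subset D_j$. Let $x'\in G_j'$. In the rest frame, the vertical line of the original coordinates through $(x',\phi(x'))$ is
$$
\tau\mapsto(x'+\tau p_j,\ \phi(x')-\tau).
$$
It meets the graph of $v_j$ at a single $\tau_*>0$. For $0\le\tau\le\tau_*$, as long as $x'+\tau p_j\in\overline B_4$,
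$$
\phi(x'+\tau p_j)\ge\phi(x')-\tau\ge v_j(x'+\tau p_j).
$$
So $x'+\tau p_j$ cannot reach $\partial B_4$. The meeting point lies over $B_4$, and thus $\Psi_j(x')\in D_j$.

Lemma 2.4 now gives
$$
\kappa\,\lambda_j\int_{B'}(1-|D\phi|)\,dx'\le\kappa|G_j|\le|\mu_j|(D_j).
$$
The integral is positive and independent of $j$. This contradicts the hypothesis and proves the claim.

By Lemma 2.3, letting $\kappa\downarrow0$ gives $\bar v\le v$. Replacing $u_j,\mu_j,p_j$ by their opposites gives $\bar v\ge v$. ∎

**Lemma 4.2 (Flatness).** *For every $\varepsilon\in(0,1)$ there is $\delta=\delta(n,\varepsilon)>0$ with the following property. Let $u$ be a local minimizer in $\Omega$. Let $p$ be a steepest slope at radius $r$, with $s=s(r)>0$. Assume that*
$$
E_p(9s)\cap K_{9s}\Subset\Omega,\qquad|\mu|(E_p(9s)\cap K_{9s})\le\delta\lambda_ps^{n-1}.
$$
*Then there are a slope $q$ and a radius $\varrho$ such that*
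$$
\mathsf d(p,q)\le1/\delta,\qquad0<\varrho\le s\exp(-\mathsf d(p,q)),\qquad\sup_{B_\varrho}|w_q|\le\varepsilon\varrho .
$$

*Proof.* Suppose that the statement fails for $\delta=1/j$, for every $j$. Scale the counterexamples so that $s=1$. Passing to a subsequence, we have $v_j\to v$ locally uniformly, $\mathbf e_j\to\mathbf e$ and $p_j\to p_*$. Here $|p_*|\le1$ and $p_*$ is parallel to $\mathbf e$.

By (2.5), $v(0)=v(\mathbf e)=0$. By Lemma 4.1, $v$ minimizes $\mathcal E_0(\cdot\,;B_4)$.

*Step 1: No light segment crosses $B_4$ through the origin.* Suppose that $v(t\theta)=t$ for $|t|\le4$, where $|\theta|=1$. The inequality $|v(t\theta)-v(\mathbf e)|\le|t\theta-\mathbf e|$ at $t=\pm4$ gives
$$
|\langle\theta,\mathbf e\rangle|\le1/8 .
$$

Consider the point of the $j$-th graph over $x'=4\theta$. Its separation from the origin tends to zero, and its $y$-coordinate $y_j$ tends to $4(\theta+p_*)$. For large $j$, (2.5) gives $A_{p_j}y_j\in K_1\subset B_{\lambda_j}$. Consequently
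$$
|\langle y_j,\mathbf e_j\rangle|<1,\qquad|y_j|<\lambda_j .
$$
The first inequality gives $|\langle\theta+p_*,\mathbf e\rangle|\le1/4$, and hence $|p_*|\le3/8$. Then $\lambda_j<2$ for large $j$, while $|y_j|\to4|\theta+p_*|\ge5/2$. This contradicts the second inequality.

*Step 2: The new frame.* By Step 1 and Theorem 2.1(b), $v$ is smooth near the origin, and $\xi:=Dv(0)$ satisfies $|\xi|<1$. Let $q_j$ be the slope, in the original coordinates, of the hyperplane $t'=\langle\xi,x'\rangle$. Then $\mathsf d(p_j,q_j)=\operatorname{artanh}|\xi|$ does not depend on $j$.

Up to a spatial rotation, the rest frame of $q_j$ is obtained from that of $p_j$ by a fixed boost. After this boost, the graphs converge locally uniformly to a graph tangent to the horizontal hyperplane at the origin. So there is an arbitrarily small $\varrho>0$ such that $|v_{q_j}|\le\varepsilon\varrho$ on $B_{2\varrho}$ for all large $j$.

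For $y\in B_\varrho$, the function $\tau\mapsto\tau-v_{q_j}(y-\tau q_j)$ then has a zero in $[-\varepsilon\varrho,\varepsilon\varrho]$. That zero is $w_{q_j}(y)$. The conclusion of the lemma thus holds for large $j$, a contradiction. ∎

The following proposition contains both potential estimates.

**Proposition 4.3.** *There is $c_*=c_*(n)$ with the following property. Let $u$ be a local minimizer in $\Omega$. Let $p$ be a steepest slope at radius $r$, with $s=s(r)>0$. If*
$$
E_p(10s)\cap K_{20s}\Subset\Omega\qquad\text{and}\qquad\mathbf J_p(0,10s)\le1/c_*,
$$
*then the origin is regular and $\Lambda(r)/c_*\le h_u(0)\le c_*\Lambda(r)$.*

*Proof.* Integration over $[9s,10s]$ shows that
$$
|\mu|(E_p(9s)\cap K_{9s})\le10^n\lambda_ps^{n-1}\,\mathbf J_p(0,10s).
$$
For large $c_*$, Lemma 4.2 therefore applies with $\varepsilon=\varepsilon_0/2$. It provides $q$ and $\varrho$, with $N:=\exp\mathsf d(p,q)\le c$ and $N\varrho\le s$.

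By (2.1) and (2.4), $E_q(\varrho)\subset E_p(s)\cap K_{2s}\Subset\Omega$. By (2.4) again,
$$
\mathbf J_q(0,\varrho)\le N^n\,\mathbf J_p(0,s)\le\varepsilon_0/2
$$
for large $c_*$. Proposition 3.3(ii) shows that the origin is regular and that $\mathsf d(Du(0),q)\le c$. Hence $\mathsf d(Du(0),p)\le c$. Since $\lambda_p=\Lambda(r)$, the conclusion follows from (2.4), after enlarging $c_*$. ∎

## 5. The potential estimates, and Theorems 1.2, 1.3 and 1.5

### 5.1. Proof of Theorem 1.2

Put
$$
P:=\mathbf I_u^\mu(\rho),\qquad s_1:=\rho/20,\qquad r_1:=\sup_{K_{s_1}}|x|,\qquad\lambda_1:=\Lambda(r_1)=r_1/s_1 .
$$
For $r\le r_1$ we have $s(r)\le s_1$. By (3.7), Proposition 4.3 applies at such a radius whenever
$$
2^{n-1}c_*\,\mathbf I_u^\mu(20s(r))\le\Lambda(r)<\infty . \tag{5.1}
$$

Let $\lambda_*:=\max\{\lambda_1,2^{n-1}c_*P\}$. The function $\Lambda$ is continuous with values in $[1,\infty]$, and $\Lambda(r_1)\le\lambda_*$. There are therefore two cases.

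- We have $\Lambda(r)=\lambda_*$ for some $r\le r_1$. Then (5.1) holds at this radius.
- We have $\Lambda(r)<\lambda_*$ for all $r\le r_1$. Then (5.1) holds for small $r$, since its left-hand side tends to zero and $\Lambda\ge1$.

In both cases the origin is regular and $h_u(0)\le c_*\lambda_*$. By (2.6), $\lambda_1\le c\,|K_\rho|/\rho^n$, and (1.3) follows.

Finally, either $\lambda_1\le2^{n-1}c_*P$, or (5.1) holds at $r_1$ and then $\lambda_1\le c_*h_u(0)$. Since $\operatorname{diam}K_{s_1}\le2\lambda_1s_1$, this proves (1.4). ∎

### 5.2. Proof of Theorem 1.3

Normalize $x=0$ and $u(0)=0$. By Fubini's theorem, the integral in (1.5) equals $(n-1)P$, where $P:=\mathbf I_u^\mu(\infty)$. The behaviour of $u$ at infinity implies that every $K_\rho$ is bounded, and that
$$
|K_\rho|/\rho^n\to|B_1|\lambda_p,\qquad\rho^{-1}\sup_{B_\rho}|w_p|\to0\qquad\text{as }\rho\to\infty .
$$

If $2^nP\le\varepsilon_0\lambda_p$, apply Proposition 3.3(ii) and (3.7), and let $\rho\to\infty$. This gives regularity and $|\partial H(Du(0))-\partial H(p)|\le cP$.

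Otherwise $\lambda_p\le cP$. Theorem 1.2 then gives regularity and $h_u(0)\le c(\lambda_p+P)\le cP$. The left-hand side of (1.5) is at most $h_u(0)+\lambda_p$, so (1.5) holds in this case too. ∎

### 5.3. Proof of Theorem 1.5

Suppose first that $\Lambda(r)=\lambda$ for some $r\le R$. Let $p$ be a steepest slope at that radius, so that $s=r/\lambda$. Then $E_p(10s)\subset B_{10R}$. Proposition 4.3 applies by (3.7), and gives both bounds.

Otherwise, by continuity, $\Lambda(r)<\lambda$ for all $r\le R$. Hence $K_s\subset B_{\lambda s}$ for $s\le R/\lambda$. Since $B_s\subset E_p(s)$, the hypothesis implies that $\mathbf I_1^\mu$ is finite for small radii, and then so is $\mathbf I_u^\mu$. By Theorem 1.2 the origin is regular, and $h_u(0)=\lim_{r\to0}\Lambda(r)\le\lambda$. ∎

### 5.4. Proof of Corollary 1.7

The ellipsoid $E_p(x,t)$ is covered by $c\lambda_p$ balls of radius $t$. Thus, for all $p$ and $x$,
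$$
\mathbf R_p^\mu(x,\rho)\le c\int_0^\rho\omega_\mu(t)\,\frac{dt}t . \tag{5.2}
$$
Apply Proposition 4.3 at the radius $r=\sup_{K_s(x)}|\cdot-x|$. For a suitable $c$ we obtain the implication
$$
K_{20s}(x)\Subset\Omega,\quad\int_0^{10s}\omega_\mu(t)\frac{dt}t\le\frac1c\quad\Longrightarrow\quad x\text{ is regular and }\ h_u(x)\le c\,\frac{\operatorname{diam}K_s(x)}s . \tag{5.3}
$$
So every $x_0\in\Omega_u$ is regular.

Let $q:=Du(x_0)$ and $0<\varepsilon<\varepsilon_0/3$. Choose $\varrho$ so small that $E_q(x_0,\varrho)\Subset\Omega$, that $\sup_{B_\varrho}|w_q|\le\varepsilon\varrho$, and that the right-hand side of (5.2), with $\rho=\varrho$, is at most $\varepsilon$.

At every base point $x$ sufficiently close to $x_0$, the flatness bound holds with $2\varepsilon$. By Proposition 3.3(ii), $x$ is regular and $\mathsf d(Du(x),q)\le c\varepsilon$. Regular points lie on no light segment, so they belong to $\Omega_u$. Hence $\Omega_u$ is open and $Du$ is continuous there.

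The constraint $|Du|\le1$ is now inactive on compact subsets of $\Omega_u$, and the first variation gives (1.1). ∎

## 6. Size of the singular set and Theorem 1.4

The proof replaces $u$ by a more regular minimizer that coincides with it on a large set. Replacements of this type are familiar from obstacle problems, and are used in [8] for Calderón–Zygmund estimates. Here the size of the contact set is measured with a Frostman measure.

*Step 1: Reductions.* By exhaustion it suffices to fix a bounded convex open set $D\Subset\Omega$ and to consider the points of $D$ from which no light segment reaches $\partial D$. Let $S$ be the Borel set of those points which are not regular, or at which $\mathbf I_1^\mu$ is infinite for every radius.

At a regular point, $K_s\subset B_{Cs}$ for small $s$. So $\mathbf I_u^\mu$ is finite for small radii at the remaining points. We must prove that $\dim_{\mathcal H}S\le n-1$.

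Suppose not. Frostman's lemma [16, Theorem 8.8] gives $\alpha\in(0,1)$ and a nonzero finite measure $\nu\ge0$, with compact support in $S$, such that
$$
\nu(B_t(x))\le t^{n-1+\alpha}\qquad\text{for all }x\text{ and }t .
$$
By Fubini's theorem, for small $\rho$,
$$
\int\mathbf I_1^\mu(x,\rho)\,d\nu(x)\le|\mu|(D)\,\rho^\alpha/\alpha<\infty . \tag{6.1}
$$
For $r>0$ put $\nu_r(y):=\nu(B_r(y))/|B_r|$. This is a bounded function, and the measure $\nu_r\,dy$ satisfies the same growth bound as $\nu$. Fix $k>2|\mu|(D)/\nu(\mathbb R^n)$.

*Step 2: The replacement.* Let $u_r$ minimize
$$
\int_DH(Dv)\,dx+k\int_D|v-u|\,\nu_r\,dx
$$
among weakly spacelike $v$ with $v=u$ on $\partial D$.

The second term is convex and continuous on $L^1(D)$. By the sum rule for subdifferentials [11, Chapter I, Proposition 5.6], there is a function $f_r$ with $|f_r|\le k\nu_r$ such that $u_r$ minimizes $\mathcal E_{f_r}(\cdot\,;D)$ for its boundary values. In particular,
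$$
\omega_{f_r}(t)\le k\,t^\alpha\qquad\text{for all }r\text{ and }t. \tag{6.2}
$$

Let $z:=u_r-u$ and $z_t:=\max\{-t,\min\{z,t\}\}$. Almost everywhere, the gradients of $u+z_t$ and $u_r-z_t$ are $Du$ and $Du_r$ in some order. These two functions are therefore competitors for $u$ and $u_r$, respectively. When we add the two minimality inequalities, the terms containing $H$ cancel, and we find
$$
k\int_D|z_t|\,\nu_r\,dx\le-\int_Dz_t\,d\mu\le t\,|\mu|(D).
$$
Dividing by $t$ and letting $t\downarrow0$ gives
$$
\int_{\{u_r\ne u\}}\nu_r\,dx\le|\mu|(D)/k . \tag{6.3}
$$

*Step 3: Choice of a point.* Let $Z_r$ be the set of points $x$ such that $\{u_r\ne u\}$ occupies more than half of $B_r(x)$. By Fubini's theorem and (6.3),
$$
\nu(Z_r)\le2|\mu|(D)/k<\nu(\mathbb R^n).
$$
By Fatou's lemma and (6.1), there are a point $x_0\in\operatorname{supp}\nu$ with $\mathbf I_1^\mu(x_0,\rho)<\infty$ and a sequence $r_j\downarrow0$ with $x_0\notin Z_{r_j}$. In particular $u_{r_j}(x_0)\to u(x_0)$.

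Now $u_{r_j}=u$ on $\partial D$, and $\ell_u(x_0,\cdot)>0$ on $\partial D$. So there are $s>0$ and a ball $V$ centred at $x_0$ with the following property: for $x\in V$ and large $j$, the Lorentzian ball $K_{20s}(x)$ of $u_{r_j}$ is compactly contained in $D$.

By (6.2), we may decrease $s$, independently of $j$, so that (5.3) applies to $u_{r_j}$. Thus there is $\theta<1$ such that
$$
|Du_{r_j}|\le\theta\quad\text{in }V\text{ for all large }j . \tag{6.4}
$$

*Step 4: Blow-up.* Along a subsequence, the functions
$$
\frac{u(x_0+r_jy)-u(x_0)}{r_j},\qquad\frac{u_{r_j}(x_0+r_jy)-u(x_0)}{r_j}
$$
converge locally uniformly to limits $U$ and $W$. For each $j$ they agree on at least half of $B_1$. Hence $U=W$ on a set of positive measure. By (6.4), $W$ is $\theta$-Lipschitz.

Since $\mathbf I_1^\mu(x_0,\rho)$ is finite, $|\mu|(B_t(x_0))=o(t^{n-1})$ as $t\to0$. Lemma 4.1, with $p_j=0$ and rescaled to arbitrary balls centred at the origin, shows that $U$ is a local minimizer in $\mathbb R^n$ with zero charge. By Theorem 2.2, $U(y)=\langle q,y\rangle$ for some $q$. Comparison with $W$ gives $|q|\le\theta$.

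At the base point $x_0$ we therefore have $r_j^{-1}\sup_{B_{r_j}}|w_q|\to0$. Also $\mathbf R_q^\mu(x_0,r_j)\to0$, by (1.6). Proposition 3.3(ii) shows that $x_0$ is regular. As $\mathbf I_1^\mu(x_0,\rho)<\infty$, this contradicts $x_0\in S$. ∎

## 7. Entire graphs, Theorem 1.8 and Corollary 1.9

### 7.1. Proof of Theorem 1.8

Normalize $x_0=0$ and $u(0)=0$, and put $P:=\mathbf I_u^\mu(\infty)$. Since no light half-line issues from the origin, $K_\rho$ is bounded for small $\rho$. By Theorem 1.2 the origin is regular. In particular $\Lambda(r)<\infty$ for all $r$.

For each $r$, either $\Lambda(r)\le2^{n-1}c_*P$, or Proposition 4.3 applies and gives $\Lambda(r)\le c_*h_u(0)$. So $\Lambda$ is bounded. That is, $|u(x)|\le\theta|x|$ for some $\theta<1$.

Since $P<\infty$, we have $|\mu|(B_R)\le|\mu|(K_R)=o(R^{n-1})$ as $R\to\infty$. By Lemma 4.1 and Theorem 2.2, there is a sequence $R_j\to\infty$ such that
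$$
u(R_jx)/R_j\to\langle p,x\rangle\quad\text{locally uniformly, with }|p|\le\theta .
$$

The quantity $\mathbf J_p(s_0,\infty)$ tends to zero as $s_0\to\infty$. For large $s_0$, apply Proposition 3.3(i) with $\rho=R_j$ and let $j\to\infty$. We obtain
$$
|w_p(y)|\le c\,\mathbf J_p(s_0,\infty)^{1/(n+1)}|y|\qquad\text{for }|y|\ge s_0 .
$$
Thus $u(x)=\langle p,x\rangle+o(|x|)$. ∎

### 7.2. Proof of Corollary 1.9

If $u$ has a light segment, this extends to a whole light line by [9, Theorem 1.1], and the graph is a null hyperplane. Assume from now on that there is none.

Let $\mu^*$ be the decreasing rearrangement of $|\mu|$. Then $|\mu|(E)\le\int_0^{|E|}\mu^*\,dt$ for every Borel set $E$. Applied to balls, this verifies the hypothesis of Corollary 1.7, so $u\in C^1(\mathbb R^n)$ with $|Du|<1$. Applied to the ellipsoids $E_q(x,s)$, which have measure $|B_1|\lambda_qs^n$, it gives
$$
\mathbf R_q^\mu(x,\infty)\le c\,\lambda_q^{-1/n}\|\mu\|_{L(n,1)}\qquad\text{for all }x\text{ and }q . \tag{7.1}
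$$
Put $\lambda_*:=(C\|\mu\|_{L(n,1)})^n$. Here $C=C(n)$ is so large that, when $\lambda_q\ge\lambda_*$, the right-hand side of (7.1) is below both $\varepsilon_0/2$ and the threshold in Theorem 1.5.

Theorem 1.5 gives $\Lambda_u(0,r)\le\max\{\lambda_*,c\,h_u(0)\}$ for every $r$. So $K_s(0)\subset B_{C's}(0)$ for some $C'$ and all $s$. Together with (7.1) for $q=0$, this gives $\mathbf I_u^\mu(0,\infty)<\infty$. Theorem 1.8 now provides the slope $p$.

If $\lambda_p\ge\lambda_*$, apply Proposition 3.3(ii) at any point $x$ and let $\rho\to\infty$. By (7.1),
$$
|h_u(x)/\lambda_p-1|\le c\,\lambda_p^{-1/n}\|\mu\|_{L(n,1)} .
$$
If $\lambda_p<\lambda_*$, then $\Lambda_u(x,R)<\lambda_*$ for large $R$, and Theorem 1.5 gives $h_u(x)\le c\lambda_*$. In both cases
$$
|h_u(x)^{1/n}-\lambda_p^{1/n}|\le c\,\|\mu\|_{L(n,1)} .
$$

Finally, bounded functions with compact support are dense in $L(n,1)$. Hence (7.1) implies that $\mathbf R_p^\mu(x,\infty)\to0$ as $|x|\to\infty$. For large $|x|$, Proposition 3.3(ii) gives $\mathsf d(Du(x),p)\le c\,\mathbf R_p^\mu(x,\infty)$. Therefore $Du(x)\to p$. ∎
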